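\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\tO}{\widetilde O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Knotted standing waves for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing cubic Schr\"odinger equation in $\R^3$, with no potential, has finite energy standing waves in the shape of non-trivial knots. Every $(m,n)$ torus knot with $n>2m$ occurs. The solutions are thin tubes along which the phase winds many times. The resulting current cancels the tension of the tube, so that its shape is decided by bending, and its axis converges to a closed Euler elastica. The construction rests on three non-degeneracy conditions, all of which we verify analytically. As applications we obtain knotted standing waves with prescribed $L^2$ norm, for general $C^1$ nonlinear terms which are cubic near zero, for the Klein--Gordon equation and for the nonlinear hydrogen atom.
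\end{abstract}

\maketitle

\section{Introduction}

Solitary waves which carry a circulating current are basic objects in the theory of nonlinear field equations. Consider the nonlinear Schr\"odinger equation (NLS) in $\R^3$
\begin{equation}\label{nls}
i\partial_t\psi+\Delta\psi-W'(|\psi|)\frac{\psi}{|\psi|}=0 .
\end{equation}
Its standing waves $\psi=u(x)e^{-i\lambda t}$ are given by the complex solutions of
\begin{equation}\label{static}
-\Delta u+W'(|u|)\frac{u}{|u|}=\lambda u .
\end{equation}
The classical way to produce a current is to impose, in cylindrical coordinates, the form $u=v(r,z)e^{i\ell\theta}$ with $\ell\neq0$. Such solutions, called vortices, go back to Lions \cite{Lions}; see also \cite{BBR,BBBS}. Bellazzini and Bonanno \cite{BB} constructed them by minimization with any large $L^2$ norm, also in the presence of singular potentials and for the nonlinear hydrogen atom. All these solutions are round rings.

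One would like to know whether such a ring can be tied into a knot. The idea of knotted particle-like solutions originates in Kelvin's vortex atoms and was revived in field theory by Faddeev and Niemi \cite{FN}; see the survey \cite{RV}. In the Faddeev model, minimizers with non-zero Hopf invariant exist \cite{LY}, but the information on their knot type is numerical. Knots have been constructed rigorously as vortex tubes of steady Euler flows \cite{EP} and as nodal lines of eigenfunctions \cite{EHP}, in both cases through approximation theorems for linear equations. Equation (\ref{static}) has no topological charge, and we see no variational principle which detects a knot type. Finite energy solutions without continuous symmetries have been built from many separate bumps, as in \cite{AMPW}. Tubes carrying a current along a closed curve were constructed by Mahmoudi, Malchiodi and Montenegro \cite{MMM}, the work closest to ours. There the curve is held in place by an external potential: it must be a non-degenerate critical point of a weighted length. Without a potential this condition fails completely. To our knowledge no knotted solution of (\ref{static}) was known.

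In this paper we prove that knotted solutions exist, already for the cubic equation
$$
-\Delta u+\tfrac12u=|u|^2u \qquad\text{in }\R^3 .
$$
For all coprime integers $m\ge2$ and $n>2m$ we find infinitely many exponentially decaying solutions for which $\{|u|\ge c\}$ is a solid torus knotted as the $(m,n)$ torus knot. The precise statement is Theorem \ref{main} in Section \ref{problem}.

The mechanism is the following. Let $U$ be the ground state of the planar cubic equation. The straight tube $e^{is/\sqrt2}U(y)$, $(s,y)\in\R\times\R^2$, is a solution in which the centrifugal effect of the current cancels the tension exactly, as in the ``springs'' of the theory of cosmic strings \cite{CHT}. To leading order, such a tube is in equilibrium along \emph{every} long closed curve. We show that at the next order it behaves as an elastic rod with positive bending stiffness. Its equilibria are therefore close to critical points of $\int|\gamma''|^2$ with fixed length, and Langer and Singer \cite{LS} proved that some of these are knotted.

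The proof is in Section \ref{proof}. We begin with a conditional result, Theorem \ref{abs}. We solve the equation around an arbitrary curve up to a slowly varying force, and then move the curve so as to cancel this force. The force is of third order in the curvature, but the balance laws determine it from the first order correction alone, as in the derivation of rod theories from elasticity \cite{Mielke}. As usual for concentration on curves there is a resonance, which we avoid by a gap condition; this device and the gluing to the exterior of the tube follow \cite{dPKW,MMM}. We then verify the three assumptions of Theorem \ref{abs}: we find all bounded zero modes of the straight tube, compute its stiffness, and prove that the knots of \cite{LS} are non-degenerate. No numerical computation is used.

In Section \ref{appl} we apply the result to general nonlinear terms, to the Klein--Gordon equation and to the nonlinear hydrogen atom.

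\section{The elliptic problem}\label{problem}

We study the equation
\begin{equation}\label{eq}
-\Delta u+\tfrac12u=|u|^2u+G(|x|,|u|)\,u,\qquad u:\R^3\to\C ,
\end{equation}
where $G:(0,\infty)\times[0,\infty)\to\R$ is continuous and small. The main case is $G=0$.

We first describe the cross-section of the solutions. Let $U=U(r)$ be the positive radial solution of $-\Delta U+U=U^3$ in $\R^2$ which vanishes at infinity, let $(r,\vartheta)$ be the polar coordinates of $y\in\R^2$, and set
$$
q=1/\sqrt2,\qquad L_+=-\Delta+1-3U^2,\qquad L_-=-\Delta+1-U^2 .
$$
We use these classical facts \cite{Kwong,Wei,CGNT}. The function $U$ is strictly decreasing, and it is $O(e^{-r})$ with its derivatives. We have $L_-\ge0$ with kernel spanned by $U$. The operator $L_+$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1U,\partial_2U$. Finally
\begin{equation}\label{GN}
\|\nabla U\|_2^2=\|U\|_2^2=\tfrac12\|U\|_4^4,\qquad
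\|f\|_4^4\le \frac{2}{\|U\|_2^2}\,\|f\|_2^2\,\|\nabla f\|_2^2\quad\text{for } f\in H^1(\R^2).
\end{equation}

Next we describe the axis. For $y\in\R^2$ write $Jy=(-y_2,y_1)$ and $\bar y=(y_1,-y_2)$. Let $\eps>0$ be small, let $\tau\in\R$, and let $\kappa:\R\to\R^2$ and $\mu:\R\to\R$ be $1$-periodic and \emph{symmetric}, that is $\kappa(-\sigma)=\overline{\kappa(\sigma)}$ and $\mu(-\sigma)=\mu(\sigma)$. Up to a rigid motion, these data define a curve $\gamma$ with a positive orthonormal frame $(\bt,\bn_1,\bn_2)$ by
\begin{equation}\label{frame}
\gamma'=(1+\eps^2\mu)\bt,\quad \bt'=\kappa_1\bn_1+\kappa_2\bn_2,\quad
\bn_1'=-\kappa_1\bt+\tau\bn_2,\quad \bn_2'=-\kappa_2\bt-\tau\bn_1 .
\end{equation}
We write $\xi\cdot\bn=\xi_1\bn_1+\xi_2\bn_2$ and $D=\partial_\sigma+\tau J$, so that $(\xi\cdot\bn)'=D\xi\cdot\bn-(\kappa\cdot\xi)\bt$. By periodicity, the shift $\sigma\mapsto\sigma+1$ of the framed curve is induced by a rigid motion $R$. By symmetry, the half-turn $S$ about the line $\gamma(0)+\R\bn_1(0)$ maps $\gamma(\sigma)+y\cdot\bn(\sigma)$ to $\gamma(-\sigma)+\bar y\cdot\bn(-\sigma)$.

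A curve with $\mu=0$ is an \emph{elastica} if, for some constant $\Lambda$,
\begin{equation}\label{elastica}
D^2\kappa+\tfrac12|\kappa|^2\kappa=\Lambda\kappa .
\end{equation}
This is the Euler--Lagrange equation of $\int|\kappa|^2$ with fixed length. Fix coprime integers
$$
m\ge2,\qquad n>2m .
$$
By the theorem of Langer and Singer \cite{LS}, \emph{there is a closed embedded non-planar elastica $\gamma_0$ which is an $(m,n)$ torus knot, and whose length is $n$ times the least period of its scalar curvature.} We scale it so that this period is $1$.

The curve $\gamma_0$ has the form (\ref{frame}). Indeed, in a frame with $\tau=0$ its curvature vector $K$ solves the central force equation $K''+\frac12|K|^2K=\Lambda_0K$. Put $\sigma=0$ at an extremum of $|K|$ and turn the frame so that
\begin{equation}\label{Kdata}
K(0)=(p_1,0),\qquad K'(0)=(0,p_2).
\end{equation}
Here $p_1p_2\ne0$, because $\gamma_0$ is not planar. Then $K(-\sigma)=\overline{K(\sigma)}$ and $K(\sigma+1)=e^{\tau_0J}K(\sigma)$ for some $\tau_0$. So $\gamma_0$ is given by $\tau_0$ and $\kappa_0=e^{-\sigma\tau_0J}K$.

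The motion $R_0$ associated with $\gamma_0$ is a rotation of order $n$, say of angle $\Theta_0$. A motion $R$ close to $R_0$ is a screw motion, whose angle $\Theta$ and axial displacement $Z$ depend smoothly on $R$. If
\begin{equation}\label{closed}
\Theta=\Theta_0,\qquad Z=0,
\end{equation}
then the framed curve closes after $n$ periods. Around the dilated curve $\gamma/\eps$ we use the coordinates
$$
\Phi(s,y)=\eps^{-1}\gamma(\sigma)+y\cdot\bn(\sigma),\qquad \sigma=\eps s .
$$
For a large integer $\ell$ we choose
$$
\eps=\frac{qn}{2\pi\ell},\qquad \rho=(\log\eps)^2 ,
$$
so that $e^{iqs}$ winds exactly $\ell$ times along the closed curve. We can now state the main theorem.

\begin{thm}\label{main}
Let $m\ge2$ and $n>2m$ be coprime. There is a set $\mathcal S$ of integers, containing at least one of any two consecutive large integers, with the following property. For each $\ell\in\mathcal S$ let $G=G_\ell$ satisfy
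\begin{equation}\label{G}\tag{\textbf{G}}
|G(r,t)|\le \ell^{-7}(1+1/r)\qquad\text{for } r>0,\ 0\le t\le U(0)+1 .
\end{equation}
Then (\ref{eq}) has an exponentially decaying solution $u_\ell\in H^2(\R^3)$, and there is a smooth closed embedded curve $\gamma_\ell$, with coordinates $\Phi_\ell$, such that as $\ell\to\infty$:
\begin{itemize}
\item[(i)] $\gamma_\ell\to\gamma_0$ in $C^1$;
\item[(ii)] $\|u_\ell\circ\Phi_\ell-e^{iqs}U(y)\|_{C^1(\{|y|\le\rho\})}\to0$;
\item[(iii)] $u_\ell\to0$ uniformly outside the tube $\Phi_\ell(\{|y|\le\rho\})$.
\end{itemize}
In particular, if $0<c<U(0)$ and $\ell\in\mathcal S$ is large, then $\{|u_\ell|\ge c\}$ is a solid torus whose core is an $(m,n)$ torus knot, and the phase of $u_\ell$ winds $\ell$ times along the core.
\end{thm}

\begin{remark}
The simplest knot covered is the cinquefoil $(2,5)$. By \cite{LS} the knots in Theorem \ref{main} are all the non-trivial knots realized by closed elasticae. We prove nothing about other knots, such as the trefoil, and we make no claim of stability.
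\end{remark}

\section{Proof of Theorem \ref{main}}\label{proof}

We start by isolating what the construction needs. The linearization of the cubic equation at the straight tube, for perturbations $e^{iqs}\phi$, is
$$
\mathcal L\phi=-\Delta_y\phi-\partial_s^2\phi-2iq\,\partial_s\phi+\phi-2U^2\phi-U^2\bar\phi .
$$
On the Fourier coefficients of $(\Re\phi,\Im\phi)$ with frequency $\pm k$ in $s$, it is unitarily equivalent to the self-adjoint operator
$$
H(k)=\begin{pmatrix}L_++k^2&\sqrt2\,k\\ \sqrt2\,k&L_-+k^2\end{pmatrix}\qquad\text{on }L^2(\R^2)^2 ,
$$
whose essential spectrum lies in $[\frac12,\infty)$. We write $f=f^r+f^\perp$, where $f^r$ is the average of $f$ over $\vartheta$. The operator $H(k)$ preserves this splitting.

For an affine function $p(y)$ put $f_p=pU+\nabla p\cdot\nabla U$. By (\ref{GN}), $f_p$ is orthogonal to $\ker L_+$, so we may define
$$
\mathcal K(p,\tilde p)=\frac12\int_{\R^2}p\,\tilde p\,U^2dy-\la L_+^{-1}f_p,f_{\tilde p}\ra .
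$$
By rotation and reflection invariance, the matrix of $\mathcal K$ in the basis $1,y_1,y_2$ is $\operatorname{diag}(\alpha,\beta,\beta)$. The numbers $\alpha$ and $\beta$ are the stretching and bending stiffness of the tube.

Let $A^a$ be the space of $1$-periodic functions with $\|f\|_a=\sum_j(1+|j|)^a|\hat f_j|<\infty$, and let $\Pi_N$ be the projection on the modes $|j|\le N$. We use only $a\le\frac12$, and we note that
\begin{equation}\label{prod}
\|f_1f_2\|_{\pm1/2}\le\|f_1\|_{1/2}\,\|f_2\|_{\pm1/2} .
\end{equation}
Let $\mathcal B$ be the space of triples $\bp=(\kappa,\tau,\Lambda)$ with $\kappa\in A^{1/2}$ symmetric. Near $\bp_0=(\kappa_0,\tau_0,\Lambda_0)$ define the smooth map
$$
\mathcal E(\bp)=\Big((\partial_\sigma^2-1)^{-1}\big(D^2\kappa+\tfrac12|\kappa|^2\kappa-\Lambda\kappa\big),\ \Theta-\Theta_0,\ Z\Big)\in\mathcal B ,
$$
where $\Theta$ and $Z$ are computed with $\mu=0$. Then $\mathcal E(\bp_0)=0$ and $\mathcal E'(\bp_0)=I+\mathcal C$ with $\mathcal C$ compact.

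\begin{thm}\label{abs}
The conclusion of Theorem \ref{main} holds under the following assumptions.
\begin{itemize}
\item[\textbf{(A1)}] There is $k_c>0$, with $k_c/(nq)\notin\Z$, such that $H(k)$ is invertible for all $k>0$ other than $k_c$. Near $k_c$ we have $\|H(k)^{-1}\|\le C|k-k_c|^{-1}$, and $H(k_c)$ is invertible on the functions with $f^r=0$.
\item[\textbf{(A2)}] $\alpha\ne0$ and $\beta\neq0$.
\item[\textbf{(A3)}] $\mathcal E'(\bp_0)$ is injective.
\end{itemize}
\end{thm}

\begin{proof}
Let $\theta=k_c/(nq)$ and let $\mathcal S$ consist of the large $\ell$ with $\operatorname{dist}(\ell\theta,\Z)\ge\frac12\operatorname{dist}(\theta,\Z)$. Two consecutive integers cannot both violate this inequality. Functions of period $1/\eps$ in $s$ have the frequencies $k_j=2\pi\eps j$, and $k_c=2\pi\eps\ell\theta$. Hence
\begin{equation}\label{gap}
\big||k_j|-k_c\big|\ge \eps/C\qquad\text{for } j\in\Z,\ \ell\in\mathcal S .
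\end{equation}

We choose a small $d>0$, then $\delta>0$ small with respect to $d$, and then let $\ell\to\infty$. Constants $C$ are independent of $d,\delta,\ell$. The symbols $O$ and $o$ may depend on $\delta$, and $\tO$ means $O$ up to a power of $\rho$. Let $N$ be the largest integer with $k_N\le\delta$, and let $\Pi_N$ act on the first component of $\mathcal B$. Let $\chi_a(y)=\chi(|y|/a)$, where $\chi$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Functions on the cylinder $(\R/\eps^{-1}\Z)\times\R^2$ are called symmetric if $f(-s,\bar y)=\overline{f(s,y)}$. Our parameters are symmetric $\bp,\mu,h$ with
\begin{equation}\label{param}
\begin{gathered}
\bp=\Pi_N\bp,\quad\|\bp-\Pi_N\bp_0\|_{\mathcal B}\le d,\qquad \mu=\Pi_N\mu,\quad\|\mu\|_0\le\eps^{-1/4},\\
\operatorname{supp}h\subset\{|y|\le2\rho\},\qquad\|h\|_{H^1}\le\eps^5 .
\end{gathered}
\end{equation}
The function $h$ on the cylinder will account for the exterior of the tube. All the objects constructed below inherit the symmetry and depend continuously on the parameters, and all estimates are uniform in the parameters. Until Step 5 the curve need not be closed.

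\medskip
\emph{Step 1: the linear problem.} For $f=\sum_jf_j(y)e^{ik_js}$ let
$$
\|f\|_{Y}=\sum_j\|f_j\|_{L^2},\qquad \|f\|_{X}=\sum_j\big(\|f_j\|_{H^2}+k_j^2\|f_j\|_{L^2}\big).
$$
Uniformly in $\eps$, the space $X$ is an algebra contained in $L^\infty$, and $\|h\|_Y\le C\|h\|_{H^1}$. The kernel of $H(0)$ corresponds to $V=(V_0,V_1,V_2)=(iqU,\partial_1U,\partial_2U)$. Given $f\in Y$, we look for $\phi$ and an $\R^3$-valued function $c=\Pi_Nc$ of $\sigma$ such that
$$
\mathcal L\phi=f+c\cdot V,\qquad \Pi_N\Re\int\phi\,\overline{V_i}\,dy=0\quad(i=0,1,2).
$$
For $|k_j|\le\delta$ this means inverting the compression of $H(k_j)$ to $(\ker H(0))^\perp$, which has an inverse bounded by $C$. For $|k_j|>\delta$ we invert $H(k_j)$, using (A1), (\ref{gap}) and coercivity for large $k$. We obtain a unique solution $\phi=\mathcal Gf$, with $\|c\|_0\le C\|f\|_Y$ and
\begin{equation}\label{lin}
\|\phi^\perp\|_X=O(\|f^\perp\|_Y),\qquad \|\phi^r\|_X=O(\eps^{-1}\|f^r\|_Y),\qquad \|\Pi_{2N}\phi\|_X=O(\|f\|_Y).
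\end{equation}

\medskip
\emph{Step 2: the problem in the tube.} Put
$$
g=1+\eps^2\mu-\eps\,\kappa\cdot y,\qquad \mathcal D=\partial_s-\eps\tau\partial_\vartheta .
$$
On $|y|\le16\rho$ the map $\Phi$ is a local diffeomorphism with Jacobian $g$. In these coordinates $\bt\cdot\nabla=g^{-1}\mathcal D$, $\bn_i\cdot\nabla=\partial_{y_i}$ and
$$
\Delta=(g^{-1}\mathcal D)^2+\Delta_y+g^{-1}\nabla_yg\cdot\nabla_y .
$$
We extend this operator to the cylinder as $\Delta_\eps=\Delta_0+\chi_{8\rho}(\Delta-\Delta_0)$, where $\Delta_0=\partial_s^2+\Delta_y$, and we solve
\begin{equation}\label{inner}
-\Delta_\eps\Psi+\tfrac12\Psi-|\Psi|^2\Psi=e^{iqs}(h+c\cdot V),\qquad \Psi=e^{iqs}(U+\phi).
\end{equation}
With $\mathcal P=e^{-iqs}(\Delta_\eps-\Delta_0)e^{iqs}$, it suffices to solve
\begin{equation}\label{fix}
\phi=\mathcal G\mathcal N(\phi),\qquad \mathcal N(\phi)=\mathcal P(U+\phi)+U(\phi^2+2|\phi|^2)+|\phi|^2\phi+h .
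\end{equation}

The derivative $\partial_s$ does not increase the $A^0$ norms of $\kappa$ and $\mu$. Expanding $g^{-1}$ in a Neumann series we get $\mathcal P=\eps\mathcal P_1+\eps^2\mathcal P_2+\tO(\eps^{11/4})$ as operators from $X$ to $Y$. Here
$$
\mathcal P_1=\chi_{8\rho}\,e^{-iqs}\big(2(\kappa\cdot y)\partial_s^2+(\partial_s\kappa\cdot y)\partial_s-\kappa\cdot\nabla_y-2\tau\partial_\vartheta\partial_s\big)e^{iqs}=\tO(1),
$$
and $\mathcal P_2$ is the sum of $\mathcal P_\mu=-\chi_{8\rho}\,e^{-iqs}(2\mu\partial_s^2+(\partial_s\mu)\partial_s)e^{iqs}$ and of a term $\tO(1)$ quadratic in $(\kappa,\tau)$. Let
$$
\phi_1=\mathcal G\mathcal P_1U,\qquad \phi_2=\mathcal G\big(\mathcal P_2U+\mathcal P_1\phi_1+U(\phi_1^2+2|\phi_1|^2)\big).
$$
These functions contain only modes $|j|\le2N$. By (\ref{lin}), $\phi_1=O(1)$ and $\phi_2=\mathcal G\mathcal P_\mu U+\tO(1)=O(\eps^{-1/4})$. Moreover $\phi_1^r=0$.

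Writing $\phi=\eps\phi_1+\eps^2\phi_2+\varphi$, equation (\ref{fix}) becomes $\varphi=\mathcal G\mathcal M(\varphi)$, where $\|\mathcal M(0)\|_Y=\tO(\eps^{11/4})$. We work in the ball
$$
\|\varphi\|_*:=\|\varphi^r\|_X+\eps^{-1/2}\|\varphi^\perp\|_X\le\eps^{3/2}.
$$
There $\mathcal M'(\varphi)=\eps\mathcal M_1+O(\eps^{3/2})$, where
$$
\mathcal M_1f=\mathcal P_1f+2U(\phi_1f+\bar\phi_1f+\phi_1\bar f).
$$
The important point is that $(\mathcal M_1f)^r=0$ when $f$ is radial. Consequently
$$
\|(\mathcal M'f)^r\|_Y\le \tO(\eps)\|f^\perp\|_X+O(\eps^{3/2})\|f\|_X\le\tO(\eps^{3/2})\|f\|_*,\qquad \|\mathcal M'f\|_Y\le\tO(\eps)\|f\|_* .
$$
By (\ref{lin}), $\mathcal G\mathcal M$ has Lipschitz constant $\tO(\eps^{1/2})$ for $\|\cdot\|_*$, and $\|\mathcal G\mathcal M(0)\|_*=\tO(\eps^{7/4})$. So it has a unique fixed point in the ball, and $\|\varphi\|_*=\tO(\eps^{7/4})$. Then $\mathcal M(\varphi)$, and hence $\Pi_N\varphi$, is $\tO(\eps^{11/4})$. Thus (\ref{inner}) is solved, $\|c\|_0=o(1)$, and in $X$
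\begin{equation}\label{exp}
\phi=\eps\,\mathcal G\mathcal P_1U+\tO(\eps^{7/4}),\qquad \Pi_N\phi^r=\eps^2\,\mathcal G\mathcal P_\mu U+\tO(\eps^2).
\end{equation}

In $|y|\ge2\rho$ we have $h=0$ and $|\Psi|=O(\eps)$, and $\Psi$ vanishes at infinity. There the function $b=e^{-(|y|-2\rho)/2}$ satisfies $(-\Delta_\eps+\frac12-|\Psi|^2)b\ge b/8$. The maximum principle, applied to $\Re\Psi$ and $\Im\Psi$, and interior estimates give
\begin{equation}\label{decay}
|\Psi|+|\nabla\Psi|=O(e^{-\rho/2})\qquad\text{for }|y|\ge4\rho .
\end{equation}
This is smaller than any power of $\eps$.

\medskip
\emph{Step 3: the balance laws.} On $|y|\le8\rho$ we have $\Delta_\eps=\Delta$, so the stress tensor
$$
\Sigma=\big(\tfrac12|\nabla\Psi|^2+\tfrac14|\Psi|^2-\tfrac14|\Psi|^4\big)I-\Re(\nabla\bar\Psi\otimes\nabla\Psi)
$$
satisfies
\begin{equation}\label{div}
\operatorname{div}\Sigma=\Re\big(\overline{e^{iqs}(h+c\cdot V)}\,\nabla\Psi\big).
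\end{equation}
Let $\Sigma_{tt}=\Sigma(\bt,\bt)$ and $\Sigma_{tn}=(\Sigma(\bt,\bn_i))_{i=1,2}$. Define the tension $\sT$ and the bending moment $\sB$ by
$$
\beta\eps^2\,\sT(\sigma)=\int\chi_{4\rho}\Sigma_{tt}\,dy,\qquad \beta\eps\,\sB(\sigma)=-\int\chi_{4\rho}\,y\,\Sigma_{tt}\,dy .
$$
To compute them we expand
\begin{align*}
\Sigma_{tt}={}&\tfrac12|\nabla U|^2-\tfrac14U^4\\
&+\Big[\tfrac12(g-1)U^2+\nabla U\cdot\nabla_y\Re\phi-U^3\Re\phi-qU\partial_s\Im\phi\Big]+\dots
\end{align*}
The omitted terms are at least quadratic in $(g-1,\eps\tau,\phi)$, and contribute $\tO(\eps^2)$ in $A^0$ to both integrals. In the displayed terms, and in $\mathcal P_1U$ and $\mathcal P_\mu U$, the cut-offs can be removed at the cost of $O(e^{-\rho})$. The first line has zero first moments, and by (\ref{GN}) it has zero integral: the straight tube has no tension.

The integral of the bracket involves only $\mu$ and $\phi^r$, and its first moments involve only $\kappa$ and $\phi^\perp$. By (\ref{exp}), we need to evaluate them when $\phi$ is the linear response
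$$
\mathcal G\big((g-1)U+\nabla_yg\cdot\nabla U-iq(\partial_sg)U\big).
$$
This is done mode by mode. For a mode $p(y)e^{iks}$ of $g-1$, with $p$ affine and $|k|\le\delta$, the result is a smooth function of $k$ which does not depend on $\delta$ or $\eps$. At $k=0$ the response is $\phi=L_+^{-1}f_p$. Since
$$
\int\tilde p\,(\nabla U\cdot\nabla\phi-U^3\phi)\,dy=-\la f_{\tilde p},\phi\ra
$$
for affine $\tilde p$, the integral of the bracket against $\tilde p$ is then $\mathcal K(p,\tilde p)$. For $|k|\le\delta$ the matrix of the response thus differs from $\operatorname{diag}(\alpha,\beta,\beta)$ by at most $C\delta$. The remainder in $\sB$ is $\tO(\eps^{3/4})$ in $A^0$, so its projection by $\Pi_{2N}$ is $\tO(\eps^{1/4})$ in $A^{1/2}$. We conclude that
\begin{equation}\label{const}
\begin{gathered}
\|\Pi_{2N}\sB-\kappa\|_{1/2}\le C\delta+o(1),\\
\big\|\Pi_N\sT-\tfrac\alpha\beta\mu\big\|_0\le C\delta\|\mu\|_0+\tO(1),\qquad \|\sT\|_0=\tO(\eps^{-1/4}).
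\end{gathered}
\end{equation}
The shear stress $\Sigma_{tn}=-g^{-1}\Re(\overline{\mathcal D\Psi}\,\nabla_y\Psi)$ vanishes on the straight tube, and the linear part of $Jy\cdot\Sigma_{tn}$ is $-qU\partial_\vartheta\Im\phi$, which has zero angular average. Hence, in $A^0$,
\begin{equation}\label{shear}
\int\chi_{4\rho}\Sigma_{tn}\,dy=\tO(\eps),\qquad \int\chi_{4\rho}\,Jy\cdot\Sigma_{tn}\,dy=\tO(\eps^2).
\end{equation}

Now let $\zeta(\sigma)\in\R$ and $\xi(\sigma)\in\R^2$ be trigonometric polynomials of degree at most $N$. Consider the field
$$
\Xi=(\zeta-\eps\,\eta\cdot y)\,\bt+\xi\cdot\bn,\qquad \eta=D\xi+\zeta\kappa ,
$$
which moves each cross-section rigidly. We have $\partial_{y_i}\Xi=-\eps\eta_i\bt$ and
$$
\mathcal D\Xi=\eps(\zeta'-\kappa\cdot\xi-\eps D\eta\cdot y)\,\bt+\eps\big(\eta-\eps(\eta\cdot y)\kappa\big)\cdot\bn .
$$
Using $(\kappa\cdot y)\eta-(\eta\cdot y)\kappa=(J\kappa\cdot\eta)Jy$, we find
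$$
g\,\Sigma:\nabla\Xi=\eps(\zeta'-\kappa\cdot\xi-\eps D\eta\cdot y)\,\Sigma_{tt}+\big(\eps^2(J\kappa\cdot\eta)Jy-\eps^3\mu\eta\big)\cdot\Sigma_{tn}.
$$
As $\eta$ has degree at most $2N$, this and (\ref{shear}) give
$$
\int_0^1\!\!\int\chi_{4\rho}\,\Sigma:\nabla\Xi\ g\,dy\,d\sigma=\beta\eps^3\int_0^1\big(\sT(\zeta'-\kappa\cdot\xi)-\sF\cdot\eta\big)d\sigma ,
$$
where $\sF$ does not depend on $(\zeta,\xi)$ and $\|\sF-D\Pi_{2N}\sB\|_0=\tO(\eps^{3/4})$. In particular
\begin{equation}\label{F}
\|\sF-D\kappa\|_{-1/2}\le C\delta+o(1).
\end{equation}

We test (\ref{div}) with $\chi_{4\rho}\Xi$ over one period, and obtain
\begin{multline}\label{balance}
\int_0^1\!\!\int\chi_{4\rho}\Re\big(\overline{e^{iqs}\,c\cdot V}\ \Xi\cdot\nabla\Psi\big)g\,dy\,d\sigma\\
=\beta\eps^3\int_0^1\big(\zeta\,(\sT'+\kappa\cdot\sF-r_0)-\xi\cdot(D\sF-\sT\kappa-r_1)\big)d\sigma ,
\end{multline}
with derivatives in the sense of distributions. Here $r_0,r_1$ are the trigonometric polynomials of degree at most $N$ which represent the terms containing $h$ or $\nabla\chi_{4\rho}$. By (\ref{param}) and (\ref{decay}) each of their Fourier coefficients is $\tO(\eps^2)$, so $\|r_0\|_0+\|r_1\|_0=\tO(\eps)$.

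Choose $(\zeta,\xi)=c$. Then $\|\eps\eta\|_{L^2}\le C\|c\|_{L^2}$, and to leading order $e^{-iqs}\,\Xi\cdot\nabla\Psi=c\cdot V-\eps(\eta\cdot y)V_0$. For the real scalar product of $L^2(\R^2)$, the $V_i$ are orthogonal to each other and to $y_1V_0,y_2V_0$, and their squared norms are $\frac12\|U\|_{L^2}^2$. So the left side of (\ref{balance}) equals $(\frac12\|U\|_{L^2}^2+o(1))\|c\|_{L^2}^2$. Therefore $c=0$ as soon as
\begin{equation}\label{rod}
\Pi_N(\sT'+\kappa\cdot\sF)=r_0,\qquad \Pi_N(D\sF-\sT\kappa)=r_1 .
\end{equation}

\medskip
\emph{Step 4: the equations for the curve.} By symmetry the function $r_0-\Pi_N(\kappa\cdot(\sF-D\kappa))$ is odd. Let $t_1$ be its periodic primitive with zero mean, and put
$$
\sT_*=\Lambda-\tfrac12\Pi_N|\kappa|^2+t_1,\qquad t_2=t_1+(I-\Pi_N)\big(\sT+\tfrac12|\kappa|^2\big).
$$
By (\ref{prod}), (\ref{const}) and (\ref{F}), and since $I-\Pi_N$ has norm $O(\eps^{1/2})$ from $A^0$ to $A^{-1/2}$,
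$$
\|t_1\|_0+\|t_2\|_{-1/2}\le C\delta+o(1).
$$
Since $\kappa\cdot D\kappa=\frac12(|\kappa|^2)'$, the first equation in (\ref{rod}) holds if $\Pi_N\sT=\sT_*$. In that case $\sT=\Lambda-\frac12|\kappa|^2+t_2$, and the second equation becomes
$$
\Pi_N\big(D^2\kappa+\tfrac12|\kappa|^2\kappa-\Lambda\kappa\big)=r_1+\Pi_N\big(t_2\kappa-D(\sF-D\kappa)\big).
$$
The right side is at most $C\delta+o(1)$ in $A^{-3/2}$. The term $\eps^2\mu$ in (\ref{frame}) does not affect $\Theta$ and changes $Z$ by $o(1)$. So the last equation, together with (\ref{closed}), takes the form
$$
\Pi_N\mathcal E(\bp)=\mathbf e(\bp,\mu,h),\qquad \mathbf e=\Pi_N\mathbf e,\qquad \|\mathbf e\|_{\mathcal B}\le C\delta+o(1).
$$

By (A3), $I+\mathcal C$ is invertible. Since $\mathcal C$ is compact, $\Pi_N\mathcal C\to\mathcal C$ in norm. Hence $I+\Pi_N\mathcal C$ has a uniformly bounded inverse, which preserves the range of $\Pi_N$. Define
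\begin{equation}\label{map1}
\bp^*=\bp-(I+\Pi_N\mathcal C)^{-1}\big(\Pi_N\mathcal E(\bp)-\mathbf e\big),\qquad \mu^*=\mu-\tfrac\beta\alpha(\Pi_N\sT-\sT_*).
\end{equation}
Taylor's formula and (\ref{const}) give
$$
\|\bp^*-\Pi_N\bp_0\|_{\mathcal B}\le C(d^2+\delta)+o(1),\qquad \|\mu^*\|_0\le C\delta\eps^{-1/4}+\tO(1).
$$
So $\bp^*$ and $\mu^*$ again satisfy (\ref{param}). If $\bp^*=\bp$ and $\mu^*=\mu$, then the curve is closed and $c=0$.

\medskip
\emph{Step 5: gluing.} We attach a closed curve to every value of the parameters. The differential of $(\Theta,Z)$ at $(\kappa_0,\tau_0)$ is onto, because $\mathcal E'(\bp_0)$ is. By density it is onto on a fixed two-dimensional space of pairs $(\kappa,\tau)$ with $\kappa$ a trigonometric polynomial. The implicit function theorem gives a small correction of $(\kappa,\tau)$ in this space after which (\ref{closed}) holds. The correction is continuous in the parameters, and is zero if (\ref{closed}) already holds.

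For the corrected curve, $R$ is a rotation of order $n$ and $SRS=R^{-1}$, so the axes of $R$ and $S$ meet at a right angle. We place the curve so that $R$ and $S$ coincide with the motions $R_0$ and $S_0$ of $\gamma_0$, whose axes we take through the origin. The curve is $C^1$-close to $\gamma_0$ and has bounded curvature. Hence it is isotopic to $\gamma_0$, and its coordinates $\Phi$ embed the closed tube $|y|\le16\rho$ in the region $(C\eps)^{-1}\le|x|\le C/\eps$. Through $\Phi$ we regard $\chi_{4\rho}\Psi$ and the cut-offs as functions on $\R^3$.

We add one more parameter, a function $v$ on $\R^3$ with
\begin{equation}\label{v}
v\circ R_0=e^{iq/\eps}v,\qquad v\circ S_0=\bar v,\qquad \|e^{\eps\la x\ra}v\|_{H^2}\le\eps^6 ,
\end{equation}
where $\la x\ra=(1+|x|^2)^{1/2}$. Let $u=\chi_{4\rho}\Psi+v$ and $Q=|u|^2u-\chi_{4\rho}|\Psi|^2\Psi$, and define
\begin{equation}\label{map2}
\begin{gathered}
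h^*=e^{-iqs}\chi_\rho Q,\\
v^*=\big(-\Delta+\tfrac12\big)^{-1}\big((1-\chi_\rho)Q+[\Delta,\chi_{4\rho}]\Psi+G(|x|,|u|)u\big).
\end{gathered}
\end{equation}
The function $\chi_{4\rho}\Psi$ is bounded and has $H^1$ norm $O(\eps^{-1/2})$. On the support of $\chi_\rho$ every term of $Q$ contains a factor $v$, so $\|h^*\|_{H^1}=O(\eps^{11/2})$. Outside $|y|\le\rho$ we have $|Q|\le O(\eps^2)|v|$, up to terms supported in $4\rho\le|y|\le8\rho$. These terms and the commutator are negligible by (\ref{decay}). By (\ref{G}) and Hardy's inequality, $\|e^{\eps\la x\ra}Gu\|_{L^2}=O(\eps^{13/2})$. Hence $\|e^{\eps\la x\ra}v^*\|_{H^2}=O(\eps^{13/2})$.

Thus (\ref{map1}) and (\ref{map2}) map the convex set defined by (\ref{param}) and (\ref{v}) into itself. With the topology of $Y$ for $h$ and of $L^2\cap L^\infty$ for $v$, this set is compact and the map is continuous. Schauder's theorem gives a fixed point. At the fixed point the curve needs no correction and $c=0$. Multiplying (\ref{inner}) by $\chi_{4\rho}$ and adding the equation for $v$, we see that $u$ solves (\ref{eq}).

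Exponential decay and (iii) follow from (\ref{exp}) and (\ref{v}). The difference $u\circ\Phi-e^{iqs}U$ tends to zero uniformly on $|y|\le2\rho$, and so does its Laplacian. Interior estimates give (ii). Letting $d$ and $\delta$ tend to zero slowly as $\ell\to\infty$, we obtain (i). Finally, since $U'<0$, (ii) and (iii) show that for fixed $0<c<U(0)$ the set $\{|u|\ge c\}$ has the form $\Phi(\{|y|\le r(s,\vartheta)\})$ with $r$ positive and of class $C^1$. By (ii), the winding number of $u$ along $y=0$ is that of $e^{iqs}$, which is $\ell$.
\end{proof}

It remains to verify (A1)--(A3). In the next four lemmas, norms and scalar products of functions of $r$ are those of $L^2(r\,dr)$. By \emph{sector $j$} we mean the functions $f(r)\cos j\vartheta$ and $f(r)\sin j\vartheta$, identified with $f$. We set
$$
M=\|U\|^2,\qquad \nu=\|rU\|^2/M,\qquad e_0=-U',\qquad e_1=rU,\qquad U_*=U+rU' .
$$

\begin{lem}\label{moments}
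We have $M\le2$ and $1\le\nu<4/3$. Moreover $\alpha=\pi M$ and $\beta=\frac{\pi}{8}(5\nu-2)M$, so that \textup{(A2)} holds.
\end{lem}

\begin{proof}
Testing the inequality in (\ref{GN}) with a Gaussian gives $M\le2$. Multiplying $U''+U'/r=U-U^3$ by $r^3U$ and by $r^4U'$, and integrating, we find
$$
\int_0^\infty U'^2r^3dr=\Big(\frac\nu2+1\Big)M,\qquad \int_0^\infty U^4r^3dr=\Big(\frac{3\nu}2-1\Big)M .
$$
With (\ref{GN}) and integration by parts this gives
\begin{equation}\label{ids}
\|e_0\|^2=\la e_0,e_1\ra=M,\quad \|e_1-e_0\|^2=(\nu-1)M,\quad \la U_*,U\ra=0,\quad\|U_*\|^2=\frac{\nu M}2 .
\end{equation}
In particular $\nu\ge1$. The function $z(t)=e^tU(e^t)$ on $\R$ satisfies
\begin{equation}\label{z}
\int z^2dt=M,\qquad \int z'^2dt=\frac{\nu M}2,\qquad \int z^4dt=\Big(\frac{3\nu}2-1\Big)M .
\end{equation}
Nagy's inequality $\int z^4\le3^{-1/2}(\int z^2)^{3/2}(\int z'^2)^{1/2}$ (see \cite{Nagy}) and $M\le2$ yield $\frac32\nu-1\le(2\nu/3)^{1/2}$. This is false for $\nu\ge4/3$.

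We have $f_1=U$ and $L_+U_*=-2U$, so $\la L_+^{-1}U,U\ra=0$ and $\alpha=\pi M$. Next, $f_{y_1}=(e_1-e_0)\cos\vartheta$. In sector $1$,
\begin{equation}\label{sec1}
L_+e_0=0,\qquad L_-e_1=2e_0,\qquad L_+(r^2e_0)=4(1-U^2)e_1 ,
\end{equation}
whence $L_+(\frac14r^2e_0-\frac12e_1)=e_1-e_0$. Since $\la r^2e_0,e_1\ra=2\nu M$,
$$
\frac\beta\pi=\frac{\nu M}2-\Big\la\frac14r^2e_0-\frac12e_1,\ e_1-e_0\Big\ra=\frac{\nu M}2-\frac{(2-\nu)M}{8}=\frac{(5\nu-2)M}{8}.\qedhere
$$
\end{proof}

The next proof uses the logarithmic change of variable of \cite{GGM}, and monotone test functions in the spirit of \cite{CW}.

\begin{lem}\label{gaps}
In sector $1$ we have $L_-\ge1$, and $L_+\ge1$ on the orthogonal complement of $e_0$. In sector $0$ we have $L_-\ge1$ on the orthogonal complement of $U$, and the spectrum of $L_+$ consists of one simple negative eigenvalue and a subset of $[\frac15,\infty)$.
\end{lem}

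\begin{proof}
In sector $1$, with $r=e^t$, the quadratic forms of $L_--1$ and $L_+-1$ become those of $-\partial_t^2+1-z^2$ and $-\partial_t^2+1-3z^2$ on $\R$. The first is non-negative, because $\sup f^2\le\frac12\int(f'^2+f^2)$ and $\int z^2\le2$.

Let $-a_1^2<-a_2^2<\dots$ be the negative eigenvalues of $-\partial_t^2-3z^2$. Testing with $z$ and using (\ref{z}) gives $a_1^2\ge4\nu-3$, so $a_1^3\ge1+6(\nu-1)$ by convexity. The Lieb--Thirring inequality \cite{LT} states that $\sum a_j^3\le\frac3{16}\int(3z^2)^2$, and the right side is at most $\frac{27}{16}+\frac{81}{16}(\nu-1)$. Hence $a_2^3\le\frac{11}{16}<1$, if $a_2$ exists. So $L_+-1\ge0$ on a subspace of codimension one. As $L_+e_0=0$, the claim for sector $1$ follows.

We turn to sector $0$. Suppose that $L_-$ has a second eigenvalue $a<1$. Its eigenfunction $f$ decays exponentially and changes sign exactly once. It is orthogonal to $U$ and, integrating the equation, to $1-a-U^2$. This is impossible, because $(1-a-U^2)/U$ is strictly increasing in $r$.

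For $L_+$ we need two inequalities for $w=-U'/U$, which solves $w'+w/r=w^2+U^2-1$:
\begin{equation}\label{w}
w^2\ge1-\tfrac12U^2,\qquad 2w'\ge U^2-1 .
\end{equation}
The first holds because $U'^2-U^2+\frac12U^4$ decreases to zero. For the second, let $B=2w'-U^2+1=r(w/r)'+w^2$. Then $r^2U^2B$ vanishes at $0$ and at infinity, and
$$
(r^2U^2B)'=2r^2U^2w\,(w/r-1).
$$
At a negative minimum of $r^2U^2B$ we would have $w/r=1$ and $(w/r)'\ge0$, hence $B>0$, which is absurd.

The radial problem $L_-f=aU^2f$ has discrete spectrum and first eigenvalue $0$. With $f=U\varphi$ it reads $\mathcal A\varphi=a\varphi$, where $\mathcal A\varphi=-(rU^2\varphi')'/(rU^4)$. Take $\varphi_0=-\frac45U^{5/4}$, so that $\varphi_0'=wU^{5/4}>0$. Then $\mathcal A\varphi_0=U^{-3/4}(\frac94w^2+1-U^2)$, and by (\ref{w})
$$
U^2\,\frac{(\mathcal A\varphi_0)'}{\varphi_0'}=\frac{27}{16}w^2+\frac34+\frac54U^2+\frac92w'\ \ge\ \frac32(w^2-1)+\frac72U^2\ \ge\ \frac{11}4U^2 .
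$$
So $\mathcal A\varphi_0-\frac{11}4\varphi_0$ is non-decreasing. Let $a$ be the second eigenvalue. Its eigenfunction $\varphi$ has zero mean for the weight $rU^4$ and changes sign once, say from negative to positive. Therefore
$$
\Big(a-\frac{11}4\Big)\int\varphi\varphi_0\,rU^4dr=\int\varphi\Big(\mathcal A\varphi_0-\frac{11}4\varphi_0\Big)rU^4dr\ge0,\qquad \int\varphi\varphi_0\,rU^4dr>0 ,
$$
and $a\ge\frac{11}4$. Thus $-\Delta+1\ge\frac{15}4U^2$ on the radial functions orthogonal to $U^3$. On this subspace of codimension one, $L_+\ge\frac15(-\Delta+1)\ge\frac15$. Since $\la L_+U,U\ra=-4M<0$, the lemma is proved.
\end{proof}

For $k>0$ the operator $L_-+k^2$ is positive. So, in each sector, $H(k)$ has the same number of negative eigenvalues and the same nullity as its Schur complement
$$
H_1(k)=L_++tB_t,\qquad B_t=1-2(L_-+t)^{-1},\qquad t=k^2 .
$$

\begin{lem}\label{nonradial}
For every $k>0$, $H(k)$ is positive and invertible on the functions with $f^r=0$.
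\end{lem}

\begin{proof}
Passing from sector $1$ to sector $j\geq2$ adds $(j^2-1)/r^2$, and the essential spectrum is positive. So it suffices to show that the form of $H_1(k)$ is positive in sector $1$. There $L_-\ge1$, so $B_0=1-2L_-^{-1}$ is defined, and
$$
B_t\ge-\frac{1-t}{1+t},\qquad B_t-B_0=2tL_-^{-1}(L_-+t)^{-1}\ge\frac{2t}{1+t}L_-^{-2}.
$$
By (\ref{sec1}) and (\ref{ids}), $B_0e_0=e_0-e_1$ is orthogonal to $e_0$, and $L_-^{-1}e_0=e_1/2$. Hence
$$
\la B_te_0,e_0\ra\ge\frac{t\nu M}{2(1+t)} .
$$
Moreover $B_t=F(B_0)$ for a function $F$ on $[-1,1]$ with $0\le F'\le1$. So for $f$ orthogonal to $e_0$,
$$
|\la B_te_0,f\ra|=|\la(F(B_0)-F(0))e_0,f\ra|\le\|B_0e_0\|\,\|f\|=\sqrt{(\nu-1)M}\,\|f\| .
$$
By Lemma \ref{gaps}, the form of $t^{-1}H_1(k)$ at $ae_0+f$ is therefore at least
$$
\frac{t\nu M}{2(1+t)}\,a^2-2\sqrt{(\nu-1)M}\,|a|\,\|f\|+\frac{1+t^2}{t(1+t)}\,\|f\|^2 .
$$
This is positive definite, because $\nu<4/3$ gives $\dfrac{\nu(1+t^2)}{2(1+t)^2}\ge\dfrac\nu4>\nu-1$.
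\end{proof}

\begin{lem}\label{radial}
There is $k_c\in[\sqrt6,\sqrt{10}]$ such that, in sector $0$, $H(k)$ is invertible for all $k>0$ other than $k_c$, and $\|H(k)^{-1}\|\le C|k-k_c|^{-1}$ near $k_c$.
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection on $U$ and let $a=3-2\sqrt2<\frac15$. We have $tB_tU=(t-2)U$. On the orthogonal complement of $U$, Lemma \ref{gaps} gives $tB_t\ge t(t-1)/(t+1)\ge-a$. Hence
\begin{equation}\label{lower}
H_1(k)\ge L_+-a-2\Pi .
\end{equation}
By Lemma \ref{gaps}, $L_+-a$ is invertible with exactly one negative eigenvalue. Using $U=-\frac12L_+U_*$ and $\la L_+U_*,U_*\ra=0$, we get
$$
\la(L_+-a)^{-1}U,U\ra=\frac a4\,\la L_+(L_+-a)^{-1}U_*,U_*\ra\le\frac{\|U_*\|^2}{4(a^{-1}-5)}=\frac{\nu M}{16(\sqrt2-1)}<\frac M2 .
$$
So the rank one perturbation $L_+-a-b\Pi$ is invertible for all $b\in[0,2]$, and it still has exactly one negative eigenvalue at $b=2$. By (\ref{lower}), for every $k>0$ the operator $H(k)$ has at most one non-positive eigenvalue.

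This eigenvalue exists and is negative if $k^2<6$, since $\la H_1(k)U,U\ra=(k^2-6)M$. On the other hand, H\"older's inequality and (\ref{GN}) give $3\la U^2f,f\ra\le6\|f\|\,\|f'\|$, so $L_+\ge-8$ and $H_1(k)\ge L_++k^2-2>0$ if $k^2>10$. Finally $H'(k)\ge2k-\sqrt2\ge1$ for $k\ge2$. Hence the eigenvalue crosses zero exactly once, and with positive speed.
\end{proof}

The last lemma concerns the curve. The tangent of an elastica moves as a spherical pendulum, and we use the relations between the complete elliptic integrals of this system, as Horozov \cite{Horozov} did for the non-degeneracy conditions of KAM theory.

\begin{lem}\label{nondeg}
Assumption \textup{(A3)} holds.
\end{lem}

\begin{proof}
For $p=(p_1,p_2,\Lambda)$ near the data of $\gamma_0$, let $K_p$ solve $K''+\frac12|K|^2K=\Lambda K$ with (\ref{Kdata}). Then $|K_p|$ has a period $L$ close to $1$, and $K_p(\sigma+L)=e^{L\tau_pJ}K_p(\sigma)$. On the corresponding elastica, the shift by $L$ is a screw motion with angle $\Theta$ and displacement $Z$. We claim that $p\mapsto(L,\Theta,Z)$ has invertible differential at $\gamma_0$.

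In the frame with $\tau=0$, the vector $(\Lambda-\frac12|K|^2)\bt-K'\cdot\bn$ is constant. Write it as $\frac b2\mathbf e$, with $|\mathbf e|=1$ and $b>0$. The number $a=(\bt\times\bt')\cdot\mathbf e$ is also constant, and $ab=-2p_1p_2\ne0$. With $E=2\Lambda$ and $z=\bt\cdot\mathbf e$ we have $|K|^2=E-bz$ and
$$
z'^2=P(z):=(E-bz)(1-z^2)-a^2 .
$$
Since $\gamma_0$ is not a helix, $z$ is not constant. So it oscillates between two simple roots of $P$ in $(-1,1)$, and the third root is larger than $1$. As $z(0)$ is a simple root and $p_1^2=E-bz(0)$, we can use $(a,b,E)$ as coordinates in place of $p$.

The axis of the screw motion is parallel to $\mathbf e$, and the azimuth of $\bt$ about $\mathbf e$ has derivative $a/(1-z^2)$. Hence, with $\Theta$ taken modulo $2\pi$,
$$
L=\oint\frac{dz}{\sqrt P},\qquad \Theta=\oint\frac{a\,dz}{(1-z^2)\sqrt P},\qquad Z=\oint\frac{z\,dz}{\sqrt P},
$$
along a complex loop closely surrounding the range of $z$. The scaling $(a,b,E)\mapsto(ta,t^2b,t^2E)$ changes $(L,\Theta,Z)$ into $(L/t,\Theta,Z/t)$. As $Z=0$ at $\gamma_0$, it suffices to show that $\Theta_aZ_E-\Theta_EZ_a\ne0$ when $b=1$ and $Z=0$.

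For $b=1$ we have $P=z^3-Ez^2-z+e$, with $e=E-a^2$. Let $I_j=\oint z^jP^{-3/2}dz$. The identities $\oint d(z^jP^{-1/2})=0$ for $j=0,1,2$ give
$$
3I_2=I_0+2EI_1,\qquad I_3=2eI_0-I_1,\qquad Z=EI_3+2I_2-3eI_1 .
$$
So $3Z=(6Ee+2)I_0-(9e-E)I_1$. The two coefficients cannot both vanish, and $Z=0$ implies
$$
(I_0,I_1)=t\,(9e-E,\ 6Ee+2)
$$
for some $t$. Here $t\neq0$, since $L=I_3-EI_2-I_1+eI_0$ is a non-zero linear combination of $I_0$ and $I_1$. Differentiating the integrals we find
$$
\Theta_E=-\tfrac a2I_0,\qquad \Theta_b=\tfrac a2I_1,\qquad Z_a=aI_1,\qquad Z_E=\tfrac12(I_3-I_1)=eI_0-I_1 ,
$$
and scale invariance gives $\Theta_a=EI_0-I_1$. Therefore
\begin{align*}
\Theta_aZ_E-\Theta_EZ_a&=I_1^2-\tfrac12(E+3e)I_0I_1+EeI_0^2\\
&=t^2\,(4+E^2+18Ee+4E^3e-27e^2).
\end{align*}
The last factor is the discriminant of $P$, which is not zero. This proves the claim.

Now let $(\dot\kappa,\dot\tau,\dot\Lambda)\in\ker\mathcal E'(\bp_0)$. The function $\dot K=e^{\sigma\tau_0J}(\dot\kappa+\sigma\dot\tau J\kappa_0)$ is a symmetric solution of the linearized central force equation. So it is the derivative of $K_p$ in some direction $\dot p=(\dot p_1,\dot p_2,\dot\Lambda)$. It satisfies $\dot K(\sigma+1)=e^{\tau_0J}(\dot K+\dot\tau JK)(\sigma)$. Comparing with the derivative of $K_p(\sigma+L)=e^{L\tau_pJ}K_p(\sigma)$, we get
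$$
\dot L\,K'=(\dot L\tau_0+\dot\tau_p-\dot\tau)\,JK .
$$
Since $|K|$ is not constant, $\dot L=0$, and then $\dot\tau_p=\dot\tau$. So the family $(e^{-\sigma\tau_pJ}K_p,\tau_p)$ has derivative $(\dot\kappa,\dot\tau)$, and its period is stationary. The last two components of the linearized equation then say that $\dot\Theta=\dot Z=0$ along this family. By the claim, $\dot p=0$. Hence $\dot\Lambda=0$ and $\dot\kappa+\sigma\dot\tau J\kappa_0=0$, and periodicity gives $\dot\tau=0$ and $\dot\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $n\ge5$, Lemma \ref{radial} gives $0<k_c/(nq)\le\sqrt{20}/5<1$. So (A1) follows from Lemmas \ref{nonradial} and \ref{radial}. Lemmas \ref{moments} and \ref{nondeg} give (A2) and (A3), and Theorem \ref{abs} applies.
\end{proof}

\section{Application to nonlinear field equations}\label{appl}

We say that a function $u$ is \emph{knotted of type $(m,n,\ell)$} if $\{|u|\ge\frac12\max|u|\}$ is a solid torus whose core is an $(m,n)$ torus knot, and the phase of $u$ winds $\ell$ times along the core. Such a function vanishes somewhere on every oriented surface spanning the core. These zeros take the place of the axis of a round vortex.

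\begin{thm}\label{main2}
Let $m\ge2$ and $n>2m$ be coprime, and let $\ell\in\mathcal S$ be large.
\begin{itemize}
\item[(a)] The cubic equation $i\partial_t\psi+\Delta\psi+|\psi|^2\psi=0$ in $\R^3$ has finite energy standing waves, knotted of type $(m,n,\ell)$, with any prescribed positive $L^2$ norm.
\item[(b)] Let $W$ be of class $C^1$, with $W'(s)=\Omega s-s^3+o(s^3)$ as $s\to0$. For every $\lambda<\Omega$ close enough to $\Omega$, equation (\ref{nls}) has a finite energy standing wave $u\,e^{-i\lambda t}$ which is knotted of type $(m,n,\ell)$. If $\lambda>0$, then $u\,e^{-i\sqrt\lambda\,t}$ is a knotted solution of the Klein--Gordon equation $\partial_t^2\psi-\Delta\psi+W'(|\psi|)\psi/|\psi|=0$.
\item[(c)] For every $\lambda$ with $\Omega-\lambda$ large enough, the nonlinear hydrogen atom equation
$$
i\partial_t\psi+\Delta\psi+\frac{\psi}{|x|}-\Omega\psi+|\psi|^2\psi=0
$$
has a finite energy standing wave $u\,e^{-i\lambda t}$ which is knotted of type $(m,n,\ell)$.
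\end{itemize}
\end{thm}

\begin{proof}
Write $\lambda=\Omega-a^2/2$ with $a>0$, where $\Omega=0$ in case (a), and look for the profile in the form $a\,u(ax)$. Then $u$ must solve (\ref{eq}) with, respectively,
$$
G=0,\qquad G(r,t)=\frac1{a^2}\Big(\Omega-\frac{W'(at)}{at}\Big)-t^2,\qquad G(r,t)=\frac1{ar}.
$$
For fixed $\ell$, condition (\ref{G}) holds for all $a$ in the first case, for small $a$ in the second, and for large $a$ in the third. The estimates in Theorem \ref{main} are uniform in $G$, so (i)--(iii) show that $u$ is knotted of type $(m,n,\ell)$. In case (a) the function $u$ does not depend on $a$, and the $L^2$ norm $a^{-1/2}\|u\|_{L^2}$ of the profile takes every positive value. The statement on the Klein--Gordon equation follows from (\ref{static}).
\end{proof}

Part (b) covers the cubic--quintic and the saturable nonlinear terms. It requires no condition on $W$ away from zero.

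\end{document}
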